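# Full symplectic packings of Kähler surfaces and the symplectic Nakai–Moishezon criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every compact Kähler surface that is neither rational nor ruled, volume is the only obstruction to symplectic packing by balls, ellipsoids and concave toric domains. The case of equal volume is included, so such a surface is a symplectic ball up to a set of measure zero. We also prove the symplectic Nakai–Moishezon criterion proposed as a question by Li and Usher in 2006. The proofs apply the Hodge index theorem to closed positive currents of a generic nearby almost complex structure.

## 1. Introduction

Throughout, $M$ is a closed connected 4-manifold. We identify $H_2(M;\mathbb R)$ with $H^2(M;\mathbb R)$, and in intersection products a closed form or current stands for its class. Thus $\operatorname{vol}(M,\omega)=\omega^2/2$. "Rational or ruled" includes blow-ups. For a Kähler surface it means Kodaira dimension $-\infty$.

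Let $Q=\mathbb R_{\ge0}^2$. For $\Omega\subset Q$ put
$$X_\Omega=\{z\in\mathbb C^2:(\pi|z_1|^2,\pi|z_2|^2)\in\Omega\}.$$
This is a *concave toric domain* if $\Omega$ is the compact region under the graph of a continuous, convex, strictly decreasing function on $[0,a]$ that vanishes at $a$. Its volume is the area of $\Omega$. Balls and ellipsoids are examples.

### Previous results

Gromov [Gr] and McDuff–Polterovich [MP] found packing obstructions coming from holomorphic spheres. When $b^+=1$, Seiberg–Witten theory supplies curves along which to inflate. Biran [B1], McDuff [M2] and Li–Liu [LL] used them to show that volume and exceptional spheres give the only obstructions to ball packing. For ellipsoids and concave domains in toric targets, see [M3, CG].

When $b^+>1$ this supply of curves is missing. Latschev–McDuff–Schlenk [LMS] treated 4-tori. Entov–Verbitsky proved that packings of tori and hyperkähler manifolds by balls [EV1] and ellipsoids [EV2] are unobstructed. Their method needs nearby complex structures with no proper positive-dimensional subvariety through a very general point. Among surfaces, this restricts it to tori, K3 surfaces and their blow-ups. On other manifolds one has packing stability [B2, BHO], which concerns sufficiently small balls, and lower bounds from Seshadri constants, which need not be sharp.

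### New results

**Theorem A.** *Let $(M,\omega)$ be a compact Kähler surface that is neither rational nor ruled, and let $X_{\Omega_1},\dots,X_{\Omega_k}$ be concave toric domains. The disjoint union of their interiors embeds symplectically in $(M,\omega)$ if and only if*
$$\sum_i\operatorname{vol}X_{\Omega_i}\le\operatorname{vol}(M,\omega).$$

In particular, the Gromov width of $M$ is $\sqrt{\omega^2}$, and an open subset of full measure is symplectomorphic to a ball. The theorem covers every surface of general type and every properly elliptic surface, with every Kähler form. For example, a product of two curves of positive genus, with areas $a$ and $b$, has Gromov width $\sqrt{2ab}$, although its Seshadri constant is at most $\min(a,b)$. Together with the known rational and ruled cases, Theorem A solves the ball packing problem for all Kähler surfaces.

An *exceptional class* is the class of an embedded symplectic sphere of square $-1$.

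**Theorem B.** *Let $(M,\omega)$ be a compact Kähler surface and $\alpha\in H^2(M;\mathbb R)$. Suppose that $(\alpha^{1,1})^2>0$, that $\alpha\cdot\omega>0$, and that $\alpha\cdot E>0$ for every exceptional class $E$. Then $\alpha$ contains a symplectic form deformation equivalent to $\omega$.*

By Gromov compactness, each exceptional class is represented by a possibly reducible holomorphic rational curve. So Theorem B answers Question 1.3 of Li–Usher [LU] affirmatively. The answer was known for $p_g=0$ [LL], and Li–Usher crossed the walls of the Kähler cone given by certain configurations of curves. By contrast, a *Kähler* class must be positive on every curve.

We prove both theorems in greater generality. Say that a symplectic 4-manifold $(M,\omega)$ has **Hodge type** if, for some compatible almost complex structure $J$, the closed $J$-anti-invariant 2-forms make up a space $W$ of dimension $b^+-1$. Such forms are self-dual and orthogonal to $\omega$. Hence $W$ is a positive definite subspace of $H^2(M;\mathbb R)$, and $W^\perp$ has signature $(1,b^-)$. Write $\alpha=\alpha^{1,1}+\alpha_W$ with $\alpha^{1,1}\in W^\perp$ and $\alpha_W\in W$.

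*Theorems A and B hold for every symplectic 4-manifold of Hodge type.* The examples include:

- Kähler surfaces, with $W=\operatorname{Re}H^{2,0}$.
- All symplectic 4-manifolds with $b^+=1$, with $W=0$.
- Nilmanifolds with invariant symplectic forms, such as the Kodaira–Thurston manifold. By Nomizu's theorem, a maximal positive subspace of $[\omega]^\perp$ is represented by invariant forms. These forms and $\omega$ are self-dual for some invariant metric, which determines $J$.

I do not treat other symplectic 4-manifolds, or higher dimensions.

### Method

Call a 2-form $\beta$ *$J$-nonnegative* if $\beta(v,Jv)\ge0$ for all $v$. It *tames* $J$ if the inequality is strict for $v\neq0$. A **positive cycle** is a closed 2-dimensional current that is nonnegative on all $J$-nonnegative forms. A *$J$-curve* is the image of a somewhere injective $J$-holomorphic map from a closed connected Riemann surface, and its genus is that of the domain. It is *negative* if its square is negative.

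**Theorem C.** *On a closed almost complex 4-manifold, every positive cycle is a countable sum*
$$T=R+\sum_i\lambda_iC_i,\qquad\lambda_i>0,$$
*convergent in mass, where the $C_i$ are $J$-curves and $R$ is a positive cycle with $R\cdot S\ge0$ for every positive cycle $S$.*

Perturb the complex structure of a Kähler surface to a generic almost complex structure. All negative curves except exceptional spheres disappear. Theorem C then shows that, apart from those spheres, positive cycles have nonnegative square. Their classes are still nearly of type $(1,1)$, so they lie near the forward light cone. Sullivan's duality now produces the required symplectic forms.

Theorem C is a tool here, and I claim no priority for it. For integrable $J$ it follows from work of Siu [Siu] and Demailly [De]. Almost complex versions of Siu's decomposition are studied in [El] and [TWZZ]. I also recall the idea of Lemma 3.2, that a mean-square bound on angles makes the positive-density part of a current closed, from a 2026 announcement by OpenAI on Donaldson's tamed-to-compatible question. I have not been able to verify that reference, and a full proof is given below. Section 5 adapts the blow-down method of [MP].

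## 2. Quoted results

**Fact 1** (positivity of intersections and adjunction [MS]). A $J$-curve is smooth outside a finite set. Distinct $J$-curves meet in finitely many points, each counting positively. A curve of genus $g$ satisfies $C^2-c_1\cdot C\ge2g-2$, with equality exactly when it is embedded.

**Fact 2** (transversality [MS], [We, Ch. 2]). Let $O\subset M$ be open. After an arbitrarily small perturbation of $J$ on $O$, every $J$-curve meeting $O$ satisfies $c_1\cdot C+g-1\ge0$. A smooth path $J_t$ can be perturbed on $O$, with fixed endpoints, so that the same holds for every $t\in(0,1)$. Indeed, the moduli spaces are then manifolds of dimension $2(c_1\cdot C+g-1)$, or one more in the case of a path.

We call such structures and paths *generic on $O$*. For them, Facts 1 and 2 give $C^2\ge g-1$ for curves meeting $O$. Hence:

$(\ast)$ *Every negative curve meeting $O$ is an embedded sphere with $C^2=-1$ and $c_1\cdot C=1$.*

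**Fact 3** (McDuff [M1]; see [We, Ch. 7]). If a symplectic form $\omega$ tames $J$, and some $J$-curve of genus zero has $c_1\cdot C\ge2$, then $(M,\omega)$ is rational or ruled.

**Fact 4** (Allard's monotonicity and rectifiability theorems [Si, §§17, 40, 42]). Let $V$ be a compactly supported finite measure on pairs $(x,\xi)$ consisting of a point and a 2-plane in $\mathbb R^d$. Let $\mu$ be its projection to $\mathbb R^d$. Suppose that
$$\Big|\int\operatorname{div}_\xi Y\,dV\Big|\le\Lambda\int|Y|\,d\mu$$
for all smooth vector fields $Y$. Then the density $\nu(y)=\lim_{r\to0}\mu(B(y,r))/\pi r^2$ exists everywhere, and there is a constant $C$ such that, for all $y$ and $r$,
$$\mu(B(y,r))\le Cr^2,\qquad\int_{x\ne y}\frac{|P_\xi^\perp(x-y)|^2}{|x-y|^4}\,dV(x,\xi)\le C.\tag{1}$$
Here $P_\xi$ is the orthogonal projection onto $\xi$ and $P_\xi^\perp=1-P_\xi$. If $\nu>0$ $\mu$-almost everywhere, then $V$ is a rectifiable varifold with multiplicity $\nu$.

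**Fact 5** (Rivière–Tian [RT], De Lellis–Spadaro–Spolaor [DSS]; see [DW] for this formulation). A positive cycle that is rectifiable with integer multiplicity is a finite sum of $J$-curves.

We also use the following duality.

**Lemma 2.1** (Sullivan [Su]). *If $\alpha\cdot T>0$ for every nonzero positive cycle $T$, then the class $\alpha$ contains a symplectic form taming $J$.*

*Proof.* Let $\theta$ represent $\alpha$, and suppose that $\theta+d\Omega^1(M)$ misses the open convex cone of taming forms. The Hahn–Banach theorem gives a nonzero current that is nonnegative on the cone and nonpositive on this affine space. It is a positive cycle with $\alpha\cdot T\le0$, a contradiction. ∎

## 3. Proof of Theorem C

Choose a $J$-invariant metric $g$, put $\Theta=g(J\cdot,\cdot)$, and embed $M$ isometrically in $\mathbb R^d$. Let $G\to M$ be the bundle of complex tangent lines. We regard its elements as unit bivectors $v\wedge Jv\in\Lambda^2\mathbb R^d$. The letters $c,C$ in estimates denote positive constants independent of $\varepsilon$.

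Let $T$ be a positive cycle. Since $\Theta=1$ on $G$, we have $|T(\beta)|\le T(\Theta)\max_G|\beta|$. By the Hahn–Banach and Riesz theorems there is a positive measure $V_T$ on $G$ with
$$T(\beta)=\int\beta(\xi)\,dV_T(x,\xi).$$
Let $\mu_T$ be its projection to $M$.

Fact 4 applies to $V_T$. To see this, first let $Y$ be tangent to $M$, with flow $\phi_t$. By Wirtinger's inequality, $|d\phi_t\xi|-\Theta(d\phi_t\xi)$ is nonnegative, and for $\xi\in G$ it vanishes at $t=0$. Differentiating gives $\operatorname{div}_\xi Y=(\mathcal L_Y\Theta)(\xi)$. Since $T$ is closed,
$$\int\operatorname{div}_\xi Y\,dV_T=T(\iota_Yd\Theta),$$
which is bounded in absolute value by $C\int|Y|\,d\mu_T$. If $Y$ is normal to $M$, the second fundamental form gives $|\operatorname{div}_\xi Y|\le C|Y|$.

Thus (1) holds, and the density $\nu_T$ is a bounded Borel function.

### An intersection inequality

Complex lines at points a distance $\varepsilon$ apart can intersect negatively, but the error is only quadratic in $\varepsilon$.

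**Lemma 3.1.** *For positive cycles $T,S$ and small $\varepsilon>0$,*
$$T\cdot S\ \ge\ \frac c{\varepsilon^4}\iint_{|x-y|<\varepsilon}|\xi-\eta|^2\,dV_T(x,\xi)\,dV_S(y,\eta)\ -\ \frac C{\varepsilon^2}\int\mu_T(B(y,6\varepsilon))\,d\mu_S(y).$$

*Proof.* Let $q$ be the nearest-point projection from a tubular neighbourhood onto $M$. Choose a smooth $\rho\ge0$ on $\mathbb R^d$ with integral one, supported in $\{|s|<3\}$ and positive on $\{|s|\le2\}$. Put $\rho_\varepsilon(s)=\varepsilon^{-d}\rho(s/\varepsilon)$.

The maps $q_s(x)=q(x+s)$ are homotopic to the identity of $M$. Therefore
$$T_\varepsilon=\int(q_s)_*T\,\rho_\varepsilon(s)\,ds$$
is closed and homologous to $T$. Substitute $x+s=y+n$, where $y\in M$ and $n$ lies in the normal space $N_y$. Let $j(y,n)$ be the Jacobian, which is smooth and close to $1$. Then $T_\varepsilon(\beta)=\int_M\beta(\tau)\operatorname{vol}$ for the smooth bivector field
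$$\tau(y)=\int_G\int_{N_y}dq_{y+n}(\xi)\,\rho_\varepsilon(y+n-x)\,j(y,n)\,dn\,dV_T(x,\xi).$$
So $\eta\mapsto\operatorname{vol}(\tau\wedge\eta)$ is a smooth closed 2-form Poincaré dual to $T$, and
$$T\cdot S=\int\operatorname{vol}(\tau(y)\wedge\eta)\,dV_S(y,\eta).\tag{2}$$

Where the integrand is nonzero, $|n|<3\varepsilon$ and $|x-y|<6\varepsilon$. Put $\xi'=dq_{y+n}(\xi)$. This is a simple bivector in $T_yM$, and $|\xi'-\xi|\le C\varepsilon$ because $dq_x(\xi)=\xi$. Hence $\xi'$ lies within $C\varepsilon$ of the fibre $G_y$.

All elements of $G_y$ have the same self-dual part. So for $\eta\in G_y$, the difference $\zeta=\xi'-\eta$ satisfies $|\zeta^+|\le C\varepsilon$. Since $\xi'$ and $\eta$ are simple,
$$\operatorname{vol}(\xi'\wedge\eta)=-\tfrac12\operatorname{vol}(\zeta\wedge\zeta)=\tfrac12|\zeta|^2-|\zeta^+|^2\ \ge\ \tfrac14|\xi-\eta|^2-C\varepsilon^2.$$

Finally, the kernel $\int_{N_y}\rho_\varepsilon(y+n-x)\,j\,dn$ is at most $C\varepsilon^{-4}$. It vanishes for $|x-y|\ge6\varepsilon$ and is at least $c\varepsilon^{-4}$ for $|x-y|<\varepsilon$. Inserting these bounds in (2) proves the lemma. ∎

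By (1) and dominated convergence, the lemma gives
$$T\cdot S\ge-C\int\nu_T\,d\mu_S.\tag{3}$$
Taking $S=T$, it also gives
$$A_\varepsilon:=\varepsilon^{-4}\iint_{|x-y|<\varepsilon}|\xi-\eta|^2\,dV_T\,dV_T\le C.\tag{4}$$

### Cutting a cycle by its density

**Lemma 3.2.** *For every smooth function $f$ on $\mathbb R$, the current $f(\nu_T)T$ is closed.*

*Proof.* Drop the subscript $T$. Choose a smooth nonincreasing function $\chi$ that vanishes on $[1,\infty)$ and has $\pi\int_0^1\chi=1$. The smooth functions
$$\nu_\varepsilon(x)=\varepsilon^{-2}\int\chi(|x-y|^2/\varepsilon^2)\,d\mu(y)$$
are uniformly bounded and converge pointwise to $\nu$. Below, $\chi'$ is evaluated at $|x-y|^2/\varepsilon^2$.

For a bivector $\zeta$, define $L_\zeta$ by $\langle L_\zeta v,w\rangle=\langle\zeta,v\wedge w\rangle$. Its operator norm is at most $|\zeta|$. Apply $T$ to the differentials of the 1-forms $\chi(|x-y|^2/\varepsilon^2)\,dy_l$, with $x$ fixed. Closedness gives
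$$\int\chi'\,L_\eta(x-y)\,dV(y,\eta)=0.$$
Consequently, for $\xi\in G_x$,
$$L_\xi\nabla\nu_\varepsilon(x)=2\varepsilon^{-4}\int\chi'\,(L_\xi-P_\xi L_\eta)(x-y)\,dV(y,\eta).$$

We have $P_\xi L_\eta P_\xi=\langle\xi,\eta\rangle L_\xi$ and $L_\xi P_\xi^\perp=0$. Therefore
$$L_\xi-P_\xi L_\eta=\tfrac12|\xi-\eta|^2L_\xi+P_\xi L_{\xi-\eta}P_\xi^\perp.$$
The Cauchy–Schwarz inequality now yields
$$\int|L_\xi\nabla\nu_\varepsilon(x)|\,dV(x,\xi)\le C\varepsilon A_\varepsilon+C\sqrt{A_\varepsilon B_\varepsilon},\tag{5}$$
where
$$B_\varepsilon=\iint_{0<|x-y|<\varepsilon}\frac{|P_\xi^\perp(x-y)|^2}{|x-y|^4}\,dV(x,\xi)\,d\mu(y).$$
By (1) this integrand is integrable, so $B_\varepsilon\to0$. By (4), the right side of (5) tends to zero.

For any smooth 1-form $\gamma$,
$$T\big(f(\nu_\varepsilon)\,d\gamma\big)=-T\big(f'(\nu_\varepsilon)\,d\nu_\varepsilon\wedge\gamma\big).$$
The right side tends to zero by (5), because $|(d\nu_\varepsilon\wedge\gamma)(\xi)|\le|\gamma|\,|L_\xi\nabla\nu_\varepsilon|$. The left side tends to $(f(\nu)T)(d\gamma)$. ∎

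### The decomposition

By dominated convergence, Lemma 3.2 extends to bounded pointwise limits of smooth functions. So for each interval $I=[2^l,2^{l+1})$, $l\in\mathbb Z$, the currents
$$T_I=\mathbf 1_I(\nu_T)\,T,\qquad S_I=\nu_T^{-1}\mathbf 1_I(\nu_T)\,T$$
are positive cycles.

By the Lebesgue–Besicovitch differentiation theorem, $S_I$ has density $1$ at $\mu_{S_I}$-almost every point. Fact 4 shows that its varifold is rectifiable with multiplicity one. Its tangent planes are complex lines with the complex orientation, so $S_I$ is a rectifiable current of multiplicity one. By Fact 5 it is a finite sum of $J$-curves.

Remove their finitely many singular and intersection points. Each curve remains connected. Since $T_I=\nu_TS_I$ is closed, $\nu_T$ is almost everywhere constant on each curve. Thus $T_I$ is a finite positive combination of curves. Summing over $I$ gives
$$T=R+\sum_i\lambda_iC_i,\qquad R=\mathbf 1_{\{\nu_T=0\}}T,$$
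with convergence in mass. In particular, $R$ is a positive cycle.

For $\delta>0$, the set $Z_\delta=\{\nu_R\ge\delta\}$ lies in $\{\nu_T>0\}$, so $\mu_R(Z_\delta)=0$. The standard density estimate [Si, §3] gives
$$\mathcal H^2(Z_\delta)\le C\delta^{-1}\mu_R(Z_\delta)=0.$$
For any positive cycle $S$, the first bound in (1) shows that $\mu_S$ vanishes on $\mathcal H^2$-null sets. Hence $\nu_R=0$ $\mu_S$-almost everywhere, and (3) gives $R\cdot S\ge0$. This proves Theorem C. ∎

**Corollary 3.3.** *Suppose that a class $\alpha$ is positive on every negative $J$-curve, and on every nonzero positive cycle $S$ with $S^2\ge0$. Then $\alpha$ contains a symplectic form taming $J$.*

*Proof.* Decompose a nonzero positive cycle $T$ by Theorem C. Let $S$ be the sum of $R$ and the terms with $C_i^2\ge0$. Theorem C and Fact 1 give $S^2\ge0$. The remaining terms are negative curves, so $\alpha\cdot T>0$. Apply Lemma 2.1. ∎

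## 4. Proof of Theorem B

From now on, $(M,\omega)$ has Hodge type, with $J$ and $W$ as in the definition. For $0<r<1$, let $\mathcal J_r$ be the set of structures
$$(1+\kappa)J(1+\kappa)^{-1},$$
where $\kappa$ is a smooth $J$-antilinear endomorphism of $TM$ with $\sup|\kappa|<r$. These sets form a basis of open $C^0$-neighbourhoods of $J$, and they are convex in the coordinate $\kappa$.

**Lemma 4.1.** *For each $\delta>0$ there is $r>0$ such that $\omega$ tames every $J'\in\mathcal J_r$, and every positive cycle $T$ of such a $J'$ satisfies*
$$T_W^2\le\delta(\omega\cdot T)^2,\qquad T^2\le\Big(\frac1{\omega^2}+\delta\Big)(\omega\cdot T)^2.$$

*Proof.* Let $\beta_j$ be an orthonormal basis of $W$, and put $e=\sqrt{\delta/b^+}$. Since $\beta_j(v,Jv)=0$, the forms $\omega$ and $e\omega\pm\beta_j$ tame $J$. They therefore tame every $J'\in\mathcal J_r$ when $r$ is small. Hence $|\beta_j\cdot T|\le e\,(\omega\cdot T)$, which gives the first inequality.

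As $W^\perp$ has signature $(1,b^-)$ and contains $\omega$, we have $(T^{1,1})^2\le(\omega\cdot T)^2/\omega^2$. This gives the second. ∎

Let $\alpha$ be as in Theorem B. The sets
$$K_\delta=\{x\in W^\perp:\ \omega\cdot x=1,\ x^2\ge-\delta\}$$
are compact and decrease to $K_0$ as $\delta\to0$. The class $\alpha^{1,1}$ lies in the open forward light cone, so it is positive on $K_0$. Choose $c>0$, and then $\delta>0$, such that $\alpha^{1,1}\cdot x\ge c$ on $K_\delta$ and $\delta\,\alpha_W^2<c^2$.

Take $r$ from Lemma 4.1, and choose $J'\in\mathcal J_r$ generic on $M$. By $(\ast)$, each negative $J'$-curve represents an exceptional class, so $\alpha$ is positive on it.

Let $S$ be a nonzero positive cycle of $J'$ with $S^2\ge0$, scaled so that $\omega\cdot S=1$. Then $(S^{1,1})^2=S^2-S_W^2\ge-\delta$. Hence $S^{1,1}\in K_\delta$ and
$$\alpha\cdot S\ge c-\sqrt{\delta\,\alpha_W^2}>0.$$

By Corollary 3.3, $\alpha$ contains a symplectic form taming $J'$. Every form on the segment joining it to $\omega$ tames $J'$, and so is symplectic. ∎

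## 5. Proof of Theorem A

Assume now that $(M,\omega)$ is neither rational nor ruled. An embedding of a compact domain means an embedding of a neighbourhood of it. We first construct taming forms with logarithmic poles, then turn the poles into embedded domains, and finally pass to the case of equal volume.

### 5.1. Poles and models

Let $J_0$ be the standard complex structure on $\mathbb C^2$, and put $d^cu=-\frac1{4\pi}\,du\circ J_0$. The standard symplectic form is $dd^c(\pi|z|^2)$.

For a finite set $A\subset\mathbb Z_{\ge0}^2\setminus\{0\}$ that meets both axes, put
$$u_A=\log\sum_{m\in A}|z^m|^2,\qquad\Gamma_A=\operatorname{conv}(A)+Q.$$
A *pole* is a finite sum $u=\sum c_lu_{A_l}$ with $c_l>0$. Its polygon is the Minkowski sum $\Gamma(u)=\sum c_l\Gamma_{A_l}$.

A pole is plurisubharmonic, and its sublevel sets are compact and shrink to the origin. It is a convex nondecreasing function of the variables $s_j=\log|z_j|^2$, and $\nabla_su\in\Gamma(u)$.

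Call $\Gamma_A$ *smooth* if the primitive normals of any two consecutive edges form a basis of $\mathbb Z^2$. We recall the toric dictionary in this case [Fu].

- The normal fan defines a surface obtained from $\mathbb C^2$ by successive point blow-ups over the origin. Its exceptional curves $E_j$ correspond to the bounded edges.
- Let the $j$th edge have lattice length $\ell_j$ and lattice distance $h_j$ from the origin. The monomials $z^m$, $m\in A$, generate the ideal $\mathcal O(-D_A)$, where $D_A=\sum h_jE_j$.
- The form $dd^cu_A$ extends smoothly over the blow-up, and its integral over $E_j$ is $-D_A\cdot E_j=\ell_j>0$.

Dividing $Q\setminus\Gamma_A$ into triangles with a vertex at the origin gives
$$-D_A^2=\sum_jh_j\ell_j=2\operatorname{area}(Q\setminus\Gamma_A).\tag{6}$$

**Lemma 5.1.** *For a concave toric domain $X_\Omega$, there are poles $u=u_A/N$ such that $\Gamma_A$ is smooth, $\Gamma(u)\cap\Omega=\emptyset$, and $\operatorname{area}(Q\setminus\Gamma(u))$ is arbitrarily close to $\operatorname{area}\Omega$.*

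*Proof.* The set $Q\setminus\Omega$ is convex and stable under adding $Q$. Let $\Gamma$ be the convex hull of its points in $\frac1n\mathbb Z^2$. Then $\Gamma$ misses $\Omega$, and $\operatorname{area}(Q\setminus\Gamma)\to\operatorname{area}\Omega$ as $n\to\infty$.

Refine the normal fan of $\Gamma$ to a smooth fan. The refinement is the normal fan of a lattice polygon $\Gamma'$ obtained from $Q$ by cutting off corners. For large $l$, the polygon $\Gamma+\frac1l\Gamma'\subset\Gamma$ has the required properties. Clear denominators to obtain $A$ and $N$. ∎

Fix distinct points $p_1,\dots,p_k\in M$, and disjoint Darboux charts centred at them in which $J(p_i)=J_0$. Put $M^*=M\setminus\{p_1,\dots,p_k\}$ and $\boldsymbol\Omega=(\Omega_1,\dots,\Omega_k)$.

Call $J'$ *adapted* if it is tamed by $\omega$ and equals $J_0$ near each $p_i$. Every $\mathcal J_r$ contains adapted structures: the coordinate $\kappa$ of $J_0$ vanishes at $p_i$, so we can cut it off in a small ball.

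**Definition.** Let $J'$ be adapted. A *model* for $(J',\boldsymbol\Omega)$ consists of:

1. a closed 2-form $\sigma$ on $M^*$ that tames $J'$ and is cohomologous there to $\omega$;
2. poles $u_i$ with $\Gamma(u_i)\cap\Omega_i=\emptyset$;
3. 1-forms $\gamma_i$ on punctured neighbourhoods of the $p_i$ on which, for some constant $C$ and all vectors $v$,
$$\sigma=dd^cu_i+d\gamma_i,\qquad\gamma_i(v)^2\le C\,\sigma(v,J_0v).$$

The models for a given pair $(J',\boldsymbol\Omega)$ form a convex set, because each $Q\setminus\Omega_i$ is convex.

### 5.2. Existence of models

**Proposition 5.2.** *Suppose $\sum\operatorname{area}\Omega_i<\operatorname{vol}(M,\omega)$. There is $r>0$ with the following properties, for any closed balls $B_i$ centred at the $p_i$ in the charts.*

*(a) Any $J'\in\mathcal J_r$ equal to $J_0$ on the $B_i$ has arbitrarily small perturbations outside the $B_i$ that admit a model.*

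*(b) Any smooth path $J'_t$ of such structures can be perturbed outside the $B_i$, with fixed endpoints, so that $J'_t$ admits a model for every $t\in(0,1)$.*

*Proof.* By Lemma 5.1, choose poles $u_i=u_{A_i}/N_i$ with smooth polygons missing $\Omega_i$, such that
$$w:=2\sum_i\operatorname{area}(Q\setminus\Gamma(u_i))<\omega^2.$$
Choose $\delta>0$ with $w(1/\omega^2+\delta)<1$, and take $r$ from Lemma 4.1.

Let $\Pi:\widetilde M\to M$ be the toric blow-up defined by $\Gamma_{A_i}$ at each $p_i$. An adapted $J'$ lifts to a structure $\widetilde J$ for which $\Pi$ is holomorphic. The usual small symplectic blow-ups give a symplectic form taming $\widetilde J$. Perturb the lifted structure, or path, to be generic on $O=M\setminus\bigcup B_i$, keeping the corresponding structures on $M$ in $\mathcal J_r$. Set
$$D=\sum_iD_{A_i}/N_i,\qquad\alpha=\Pi^*\omega-D.$$
By (6), $D^2=-w$. We check the hypotheses of Corollary 3.3 for $\alpha$ and $\widetilde J$.

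*Negative curves.* A curve that misses $O$ projects to a point, by the maximum principle. It is therefore one of the curves $E_j$ contracted by $\Pi$, and $\alpha\cdot E_j>0$.

By $(\ast)$, any other negative curve $C$ is a sphere with $c_1(\widetilde M)\cdot C=1$. We have
$$\Pi^*c_1(M)=c_1(\widetilde M)+\sum_ja_jE_j$$
with integers $a_j\ge1$. If $C$ met some $E_j$, then $\Pi(C)$ would be a $J'$-curve of genus zero with $c_1\ge2$. This contradicts Fact 3. Hence $C$ misses every $E_j$, and $\alpha\cdot C=\omega\cdot\Pi(C)>0$.

*Cycles of nonnegative square.* Let $S\ne0$ be a positive cycle on $\widetilde M$ with $S^2\ge0$. Then $T=\Pi_*S$ is a positive cycle on $M$. Write $[S]=\Pi^*[T]+e$, where $e$ lies in the span of the $E_j$. This span is negative definite and orthogonal to $\Pi^*H^2(M)$. By Lemma 4.1,
$$0\le-e^2\le T^2\le\Big(\frac1{\omega^2}+\delta\Big)(\omega\cdot T)^2.$$
If $\omega\cdot T=0$, then $T=0$ and $e=0$. This is impossible, since a nonzero positive cycle pairs positively with a taming symplectic form. So $\omega\cdot T>0$, and Cauchy–Schwarz gives
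$$\alpha\cdot S=\omega\cdot T-D\cdot e\ \ge\ \Big(1-\sqrt{w(1/\omega^2+\delta)}\Big)\,\omega\cdot T>0.$$

Corollary 3.3 now provides a symplectic form $\sigma$ in the class $\alpha$ that tames $\widetilde J$. The second homology of $\Pi^{-1}(\operatorname{int}B_i)$ is generated by the curves $E_j$ over $p_i$, and $\sigma$ and $dd^cu_i$ have equal integrals over them. So $\sigma-dd^cu_i=d\gamma_i$, with $\gamma_i$ smooth on this part of the blow-up. Compactness gives the required bound on $\gamma_i$ near $\Pi^{-1}(p_i)$. Restricting to $M^*$ gives a model. ∎

### 5.3. From models to embeddings

**Proposition 5.3.** *A model for $(J',\boldsymbol\Omega)$ yields a symplectic embedding of $\bigsqcup X_{\Omega_i}$ in $(M,\omega)$. Its symplectic isotopy class depends only on $(J',\boldsymbol\Omega)$ and is compatible with shrinking the $\Omega_i$. The class is unchanged by sufficiently $C^0$-small perturbations of $J'$ outside a fixed neighbourhood of the points.*

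*Proof.* **Removing the poles.** Work near one point $p_i$ and drop the index. We have
$$(du\wedge d^cu)(v,J_0v)=\frac{du(v)^2+du(J_0v)^2}{4\pi}.$$
So the bound on $\gamma$ gives a constant $\Lambda$ such that, on a punctured neighbourhood where $J'=J_0$,
$$(du\wedge\gamma)(v,J_0v)^2\le\Lambda\,(du\wedge d^cu)(v,J_0v)\,\sigma(v,J_0v).\tag{7}$$
Choose $t_0$ so that $\{u\le t_0\}$ lies in this neighbourhood. Choose $\varepsilon\in(0,1)$, the same for all $i$, so that $(1-\varepsilon)^2\Gamma(u)$ misses $\Omega$.

Take smooth nondecreasing functions $h,h_1:\mathbb R\to[0,1]$, both zero near $-\infty$, such that:

- $h=1$ near $[t_0,\infty)$, and $h'\le\varepsilon/\Lambda$;
- for some $t_1$, $h=0$ on $(-\infty,t_1]$ and $h_1=1$ on $[t_1,\infty)$.

Put $f=(1-\varepsilon)h_1+\varepsilon h$. Then $f\ge h^2$ and $f'\ge\Lambda(h')^2$. On $\{u\le t_0\}$, replace $\sigma$ by
$$\sigma'=d\big(f(u)\,d^cu+h(u)^2\gamma\big)=(f-h^2)\,dd^cu+\big[h^2\sigma+2hh'\,du\wedge\gamma+f'\,du\wedge d^cu\big].$$
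The first term on the right is $J'$-nonnegative. So is the bracket, by (7) and the inequality of arithmetic and geometric means.

The form $\sigma'$ equals $\sigma$ near $\{u=t_0\}$ and vanishes near $p_i$. Making this change at every point gives a smooth closed $J'$-nonnegative form $\sigma'$ on $M$. On $M^*$ it differs from $\sigma$ by an exact form. Since $H^2(M)\to H^2(M^*)$ is injective, $[\sigma']=[\omega]$. Therefore
$$\omega'=(1-\varepsilon)\sigma'+\varepsilon\omega$$
tames $J'$ and is cohomologous to $\omega$. Moser's argument along the segment between these forms gives a symplectomorphism $(M,\omega')\to(M,\omega)$.

**Finding the domains.** Let $H'=h_1$. On $\{u\le t_1\}$ we have $\omega'=dd^c\Phi$, where
$$\Phi=(1-\varepsilon)^2H(u)+\varepsilon\pi|z|^2.$$
The function $\Phi$ is defined on all of $\mathbb C^2$. It is smooth in $(|z_1|^2,|z_2|^2)$, with positive partial derivatives, and strictly convex in $(s_1,s_2)$. Put $m_j=\partial\Phi/\partial s_j$ and
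$$\Psi(z)=\Big(z_j\sqrt{m_j/(\pi|z_j|^2)}\Big)_{j=1,2}.$$

The map $\Psi$ is smooth. Since $d^c\Phi=\sum m_j\,d\arg z_j/2\pi$, it pulls the standard form back to $dd^c\Phi$, and so is a local diffeomorphism. It is also injective. Indeed, it preserves the arguments and the vanishing of coordinates, and the gradient of a strictly convex function is injective, both on $(\mathbb C^*)^2$ and on each punctured axis.

On $\{u=t_1\}$ we have $(m_1,m_2)\in(1-\varepsilon)^2\Gamma(u)$. Put $\Delta=Q\setminus(1-\varepsilon)^2\Gamma(u)$. The connected open set $X_\Delta$ contains $\Psi(0)=0$ and misses $\Psi(\{u=t_1\})$. Hence
$$X_\Omega\subset X_\Delta\subset\Psi(\{u<t_1\}).$$
The maps $\Psi^{-1}$, followed by the Moser map, give the embedding.

**The isotopy class.** The embedding depends smoothly on the choices. Two choices of $(\varepsilon,h,h_1)$ can be joined by translating the functions $h_1$ far to the left and then interpolating linearly. Shrinking the neighbourhood, decreasing $t_0$ or increasing $\Lambda$ only restricts the available choices. Thus a model determines an isotopy class.

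Two models for the same pair are joined by a segment of models, along which the choices can be made uniformly. They therefore determine the same class.

Finally, a model remains a model when the $\Omega_i$ shrink. It also remains one when $J'$ is perturbed slightly on a fixed compact subset of $M^*$. This proves the remaining assertions. ∎

### 5.4. Conclusion

The volume condition in Theorem A is clearly necessary. Suppose it holds. For $n\ge2$ put $\boldsymbol\Omega^n=(1-1/n)\boldsymbol\Omega$, and let $Y_n$ be the corresponding disjoint union of compact toric domains. The $Y_n$ exhaust $\bigsqcup\operatorname{int}X_{\Omega_i}$.

Apply Proposition 5.2 to each $\boldsymbol\Omega^n$, choosing the radii $r_n$ to be decreasing. Part (a) gives an adapted $J_n\in\mathcal J_{r_n}$ with a model for $\boldsymbol\Omega^n$. Proposition 5.3 gives a symplectic embedding $\varphi_n:Y_n\to M$.

We claim that $\varphi_{n+1}|_{Y_n}$ is symplectically isotopic to $\varphi_n$. Join $J_n$ to $J_{n+1}$ linearly in the coordinate $\kappa$. This path lies in $\mathcal J_{r_n}$ and equals $J_0$ on fixed small balls. After the perturbation in Proposition 5.2(b), every structure on the path admits a model for $\boldsymbol\Omega^n$; at the endpoints we use the models already chosen. By Proposition 5.3, the resulting isotopy class is locally constant along the path, hence constant. This proves the claim.

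The components of $Y_n$ are star-shaped, so the isotopy extends to a Hamiltonian isotopy of $M$. Composing successively with Hamiltonian diffeomorphisms, we may arrange that $\varphi_{n+1}|_{Y_n}=\varphi_n$ for all $n$. The union of these maps is a symplectic embedding of $\bigsqcup\operatorname{int}X_{\Omega_i}$ in $(M,\omega)$. This proves Theorem A. ∎
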